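# Analytic spheres of revolution are determined by their spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two real-analytic rotationally symmetric metrics on $S^2$ with the same Laplace spectrum are isometric. Nothing is assumed about the equators, the twist or the length spectrum. This answers Zelditch's 1998 questions on analytic Zoll spheres and on spheres of non-simple type.

## 1. Introduction

An *analytic sphere of revolution* is $S^2$ with a metric
$$g=dr^2+f(r)^2d\theta^2,\qquad 0\le r\le L,$$
where $f$ is real analytic on $\mathbb R$, odd, $2L$-periodic and positive on $(0,L)$, with $f'(0)=1=-f'(L)$. No embedding in $\mathbb R^3$ is required. The metric is *simple* if $f$ has only one critical point in $(0,L)$ and that point is nondegenerate.

**Theorem.** *Two analytic spheres of revolution whose Laplacians have the same eigenvalues, with multiplicities, are isometric.*

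**Previous results.** Brüning and Heintze [BH] proved spectral uniqueness among smooth spheres of revolution with the mirror symmetry $f(r)=f(L-r)$. Without that symmetry, the best result has been Zelditch's [Z]. It requires both metrics to be analytic and simple, to satisfy a twist condition, and to have simple length spectrum. Zelditch left open whether analytic Zoll surfaces of revolution are determined by their spectra, and whether the result extends to non-simple surfaces such as "peanuts of revolution".

Later results use labelled data. Dryden, Macedo and Sena-Dias [DMS] recover single-well metrics from the spectrum together with the weights of the circle action. Abbondandolo and Mazzucchelli [AM] classify metrics with one equator and a given marked length spectrum. These form infinite-dimensional families, so lengths alone cannot prove the Theorem.

The Theorem removes all of Zelditch's hypotheses except analyticity and rotational symmetry, which we still assume of both metrics. It covers Zoll metrics, any number of possibly degenerate equators, and arbitrary coincidences among lengths.

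**Method.** We start from Vũ Ngọc's idea [V, §4.1]: regard the spectrum as a superposition of Bohr–Sommerfeld lattices, one for each edge of a Reeb graph, and separate them by Poisson summation. That argument assumes a non-resonance condition. We replace the assumption by a counting theorem: outside a set of density zero, coincidences of lengths come from rational linear maps (§4). This lets us recover weighted sums of the lattices (§§5–6), and from them the Bohr–Sommerfeld series at the meridians, up to one scale factor (§7). A Hill discriminant along the complexified meridian converts that series into the metric (§3).

Throughout, $g$ and $\tilde g$ are isospectral, and tildes mark objects belonging to $\tilde g$. By Weyl's law their areas agree.

## 2. Action arcs and their symbols

Put $dx=dr/f$ and $\rho(x)=f^2$. The eigenvalue equation in angular mode $m$ is
$$-u_{xx}+m^2u=\lambda\rho u,\qquad x\in\mathbb R. \tag{1}$$
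Write $\lambda=\mu^2$, $h=1/\mu$ and $\nu=mh$. The formal solutions are $P^{-1/2}\exp(\pm\frac ih\int P\,dx)$, where
$$P=\sum_{j\ge0}h^{2j}P_j,\qquad P^2=f^2-\nu^2+h^2P^{1/2}\partial_x^2P^{-1/2}.$$

For $\nu>0$, a *well* is a component $(r_-,r_+)$ of $\{f>\nu\}\subset(0,L)$ with $f'(r_\pm)\ne0$. The wells form finitely many maximal continuous families, called *edges*. The edge present for small $\nu$ is the *root*. Integrating around a well of the edge $e$, set
$$I_e(\nu;h)=\frac1{2\pi}\oint P\,\frac{dr}f=I_e(\nu)+O(h^2),\qquad I_e(\nu)=\frac1\pi\int_{r_-}^{r_+}\sqrt{1-\nu^2/f^2}\,dr .$$

The *action arc* $\gamma_e$ is the graph of $I_e$ in the plane with coordinates $\xi=(m,y)$. We have $I_e'<0$, so $\tau_e:=I_e-\nu I_e'>0$. Solving $\mu I_e(m/\mu;1/\mu)=y$ formally for $\mu^2$ gives the *symbol*
$$F_e=H_e^2+q_{e,0}+q_{e,1}+\cdots$$
on the cone over $\gamma_e$. Here $H_e$ is homogeneous of degree $1$ and equals $1$ on $\gamma_e$, and $q_{e,j}$ is homogeneous of degree $-2j$. All these functions are analytic. Let
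$$\Lambda=\mathbb Z\times(\mathbb Z+\tfrac12).$$

**Bohr–Sommerfeld rule** ([Du], [C1], [V, §3]). *Let $K\subset(0,\infty)$ be compact and contain no critical value of $f$. Large eigenvalues $\lambda$ of the modes $m>0$ correspond one-to-one to pairs $(e,\xi)$, with $\xi=(m,y)\in\Lambda$ in the cone over $\gamma_e$. The correspondence is defined whenever $m/\sqrt\lambda\in K$ or $m/H_e(\xi)\in K$, and $\lambda\sim F_e(\xi)$ uniformly to all orders.*

This is the usual rule for $-h^2\partial_x^2-\rho$. Indeed, by min–max, that operator has as many eigenvalues below $-\nu^2$ as (1) has below $\mu^2$. The modes $m<0$ give a second copy of each eigenvalue.

We also use the coordinate $z=y+m$.

**Lemma 1.** *Each end of an action arc is of one of three types.*

* *Polar: $\nu\to0$ on the root. The series $J(\nu;h)=I(\nu;h)+\nu$ has even analytic coefficients near $\nu=0$, and $J(0;0)=L/\pi$. Thus the symbol continues across this end and is invariant under $R_0:(m,z)\mapsto(-m,z)$. Moreover $R_0\Lambda=\Lambda$.*
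* *Elliptic: the well shrinks to a nondegenerate maximum, of height $\nu_0$. The arc and its symbol continue analytically through $(\nu_0,0)$, with $I'(\nu_0)=-1/k$, where $k=\sqrt{-ff''}$ at the maximum.*
* *Singular: the arc has a finite endpoint with $m>0$ and vertical limiting tangent. It has no regular $C^2$ continuation through that point.*

*A simple metric has one arc, with a polar and an elliptic end. Every arc of a non-simple metric has a singular end.*

*Proof.* For the root, fix a small $\eta>0$ and take $\nu\ll\eta$. Deform the contour to the boundary of $[0,L]+i[-\eta,\eta]$, indented inward at $0$ and $L$. On the vertical sides $P/f$ is odd about the pole, so the principal values vanish. Since $\partial_x=f\partial_r$, the $P_j$ with $j\ge1$ vanish at the poles. Each indentation therefore contributes only the half-residue of $P_0\,dr/f$, which is $-\pi\nu$. By parity the horizontal sides combine into one period. Hence
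$$J(\nu;h)=\frac1{2\pi}\int_{i\eta}^{2L+i\eta}P\,\frac{dr}f, \tag{2}$$
with the branch $P_0\approx f$. The coefficients of (2) are analytic in $\nu^2$.

At an elliptic end, use a fixed contour around the maximum. The slope follows from
$$I'(\nu)=-\frac\nu\pi\int_{r_-}^{r_+}\frac{dr}{f\sqrt{f^2-\nu^2}}.$$

At any other end $\nu_1$ there are two possibilities. Either the wells tend to a nontrivial closed interval containing a critical point at level $\nu_1$, or they shrink to a degenerate maximum. In both cases $I'\to-\infty$: by Fatou's lemma in the first, and because $r_+-r_-\gtrsim|\nu-\nu_1|^{1/4}$ in the second. Dominated convergence gives $I(\nu)-I(\nu_1)=o(|\nu-\nu_1|^{1/2})$. A regular $C^2$ continuation with vertical tangent would give $|\nu-\nu_1|=O(|I(\nu)-I(\nu_1)|^2)$, a contradiction.

Finally, if an edge has a polar and an elliptic end, its turning points sweep out all of $(0,L)$ except the maximum. The metric is then simple. ∎

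## 3. The symbol at the meridians determines the metric

**Proposition 2.** *For isospectral $g$ and $\tilde g$:*

1. *$J(0;h)=\tilde J(0;h)$. In particular $L=\tilde L$.*
2. *If $\tilde J(\nu;h)=J(c\nu;h)$ near $\nu=0$ for some $c>0$, then $g$ and $\tilde g$ are isometric.*

*Proof.* Regard (1) as an equation in the complex variable $r$, with $m\in\mathbb C$. Let $D(m,\lambda)$ be the trace of its monodromy along $i\eta+[0,2L]$. This is an entire function of $(m,\lambda)$.

**Step 1: $J$ determines $D$.** For fixed $m$ and real $\mu\to\infty$ there are no turning points on this line, and $P^{-1/2}$ changes sign over a period. The WKB expansion and (2) give
$$D(m,\mu^2)=-2\cos\big(2\pi\mu J(m/\mu;1/\mu)\big)+O(\mu^{-\infty}). \tag{3}$$

Multiplication by $\sqrt f$ turns (1) into a Hill equation on $0\le t\le2L$, with an analytic complex potential $U$ and discriminant $-D$. Its solution with initial data $(1,i\mu)$ is
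$$e^{i\mu t}+\int_{-t}^tK(t,s)e^{i\mu s}ds,$$
where $K_*(u,v)=K(u+v,u-v)$ satisfies [Ma, §1.2]
$$K_*(u,v)=\tfrac12\int_0^uU+\int_0^u\!\!\int_0^vU(u'+v')K_*(u',v')\,dv'du'.$$
Picard iteration converges on a complex neighbourhood of the closed triangle $u,v\ge0$, $u+v\le2L$. So $K_*$ is analytic there. Take even and odd parts in $\mu$ and use $\mu^{-1}\sin\mu s=\int_0^s\cos\mu s'\,ds'$. This gives
$$-D(m,\mu^2)=2\cos2L\mu+\int_0^{2L}K_m(s)\cos\mu s\,ds,$$
with $K_m$ even and analytic on $[-2L,2L]$. By integration by parts, (3) determines the Taylor series of $K_m$ at $2L$, and hence $K_m$. The hypothesis of part 2 therefore implies
$$\tilde D(m,\lambda)=D(cm,\lambda). \tag{4}$$

**Step 2: factorisation of $D$.** Near $x=\mp\infty$, $\rho$ is an analytic function of $e^{\pm2x}$ with a simple zero. For $m\notin\mathbb Z$, equation (1) has Frobenius solutions
$$\varphi_\pm=e^{\pm mx}(1+O(e^{2x}))\ \text{ at }-\infty,\qquad \psi_\pm=e^{\pm mx}(1+O(e^{-2x}))\ \text{ at }+\infty .$$
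They are entire of order at most $1/2$ in $\lambda$. The solutions $\varphi_+$ and $\psi_-$ are holomorphic for $\operatorname{Re}m>-1$. Write $[u,v]=uv_x-u_xv$ and $w=[\psi_-,\varphi_+]$. Then
$$\varphi_+=a\psi_++b\psi_-,\qquad a=\frac w{2m},\qquad b=\frac{[\varphi_+,\psi_+]}{2m}.$$
The connection matrix $S=\begin{pmatrix}a(m)&b(m)\\ b(-m)&a(-m)\end{pmatrix}$ has determinant $1$.

The equation is invariant under reflection in $r=L$ and in $r=2L$. Passing above these two points multiplies the reflected Frobenius bases by $E=\operatorname{diag}(e^{i\pi m},e^{-i\pi m})$ and by $E^{-1}$ respectively. Thus $D=\operatorname{tr}(SES^{-1}E^{-1})$, that is,
$$D(m,\lambda)-2=4\sin^2(\pi m)\,b(m)b(-m)=4\sin^2(\pi m)\big(a(m)a(-m)-1\big). \tag{5}$$

At $m=1$, the Frobenius recurrence shows that $\varphi_-$ and $\psi_+$ have simple poles. Their residues are constant multiples of $\lambda\varphi_+$ and $\lambda\psi_-$. Taking limits in (5) gives
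$$D(0,\lambda)-2=-\pi^2w(0,\lambda)^2,\qquad D(1,\lambda)-2=C\lambda^2w(1,\lambda)^2. \tag{6}$$

**Step 3: proof of part 1.** The mode $m=0$ has simple spectrum, and the other modes occur in pairs. Its eigenvalues are therefore exactly the Laplace eigenvalues of odd multiplicity (cf. [BH]). They are the zeros of $w(0,\cdot)$, all simple. Also $w(0,\lambda)=-\lambda\int\rho\,dx+O(\lambda^2)$, and $2\pi\int\rho\,dx$ is the area. Hadamard's theorem gives $w(0,\cdot)=\tilde w(0,\cdot)$. Part 1 follows from (6) and (3).

**Step 4: part 2 when $c=1$.** By (4) and (5), $a(m)a(-m)=\tilde a(m)\tilde a(-m)$. Fix $\lambda<0$. Then $w$ has no zero with $\operatorname{Re}m>0$, since $-\partial_x^2-\lambda\rho\ge0$. It has none at $m=0$, by Step 3. It has none elsewhere on the imaginary axis, where $|a|^2=1+|b|^2$. Furthermore $a\to1$ as $m\to\infty$ in $\operatorname{Re}m\ge0$.

So $a(m)/\tilde a(m)$, continued to the left half-plane as $\tilde a(-m)/a(-m)$, is entire and tends to $1$. Hence $a=\tilde a$, for all $\lambda$ by analyticity. The eigenvalues $\lambda_{m,j}$ of each mode $m>0$ therefore agree.

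Their reciprocals are the eigenvalues of the kernel $(2m)^{-1}\rho(x)^{1/2}e^{-m|x-x'|}\rho(x')^{1/2}$. For $n\ge2$, with indices taken cyclically,
$$\sum_j\lambda_{m,j}^{-n}=(2m)^{-n}\int_{\mathbb R^n}\prod_i\rho(x_i)\,e^{-m\sum|x_i-x_{i+1}|}\,dx_1\cdots dx_n.$$
Substitute $x_i=x+t_i/m$ with $\sum t_i=0$, expand, and integrate by parts in $x$. The result is
$$m^{1-2n}\Big(\alpha_n\int\rho^n dx-\beta_nm^{-2}\int\rho^{n-2}\rho_x^2\,dx+o(m^{-2})\Big),$$
with universal constants $\alpha_n,\beta_n>0$. These moments determine the push-forwards of $\rho^2dx$ and $\rho_x^2dx$ under $\rho$.

We finish with the two-branch argument of [C2]. A small value $t>0$ of $\rho$ is taken exactly twice. Let $v_\pm(t)$ be the corresponding values of $|\rho_x|$. The push-forwards give $v_+^{-1}+v_-^{-1}$ and $v_++v_-$, and hence the unordered pair $\{v_+,v_-\}$. So on some interval a branch for $g$ equals a branch for $\tilde g$. Integrating gives $\tilde\rho(x)=\rho(\pm x+x_0)$ on an interval, and then everywhere by analyticity. Since $g=\rho\,(dx^2+d\theta^2)$, the metrics are isometric.

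**Step 5: a symmetry criterion.** We claim that *for any fixed $m\in(0,1)$, the function $D(m,\cdot)-2$ has no simple zero if and only if $f(r)=f(L-r)$.*

If $f$ is symmetric, centre $x$ so that $\rho$ is even. Then $b(-m)=-b(m)$, and (5) is a constant times a square.

For the converse, let $b(m,\lambda_0)=0$. Since $m<1$, Green's identity converges and gives
$$2m\,b(m,\lambda)=(\lambda-\lambda_0)\int\rho\,\varphi_+(\lambda)\psi_+(\lambda_0)\,dx .$$
Taking $\lambda=\bar\lambda_0$ shows that $\lambda_0$ is real, and differentiating shows that it is a simple zero. The same holds for $b(-m,\cdot)$. If the product has no simple zero, the two factors have the same zeros. By Hadamard's theorem they are proportional.

At the zeros of $w(m,\cdot)$, which are simple, we have $\varphi_+=b(m)\psi_-$ and $b(m)b(-m)=-1$. So $b(m)^2$ takes one value $\kappa$ at all these zeros. Viewing the solutions as functions of $r$, it follows that
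$$\frac{\varphi_+(r)\varphi_+(L-r)-\kappa\,\psi_-(r)\psi_-(L-r)}{w}$$
is entire in $\lambda$, of order at most $1/2$.

We now use Levinson's argument [Le]. On the imaginary $\lambda$-axis, the standard Bessel asymptotics at the poles give, for fixed $0<r<L$,
$$|\varphi_+(r)|,\ |\psi_-(L-r)|\asymp|\lambda|^{-(2m+1)/4}\big|e^{r\sqrt{-\lambda}}\big|,\qquad |w|\asymp|\lambda|^{-m}\big|e^{L\sqrt{-\lambda}}\big|.$$
The quotient is thus $O(|\lambda|^{-1/2})$ on that axis, and it vanishes identically by Phragmén–Lindelöf. At $\lambda=0$ this reads $e^{2m(x(r)+x(L-r))}=\kappa$. Differentiating in $r$ gives $f(r)=f(L-r)$.

**Step 6: part 2 when $c\ne1$.** Exchanging the metrics if necessary, assume $c>1$. By (4) and (6), $\tilde D(1/c,\cdot)-2$ has no simple zero. So $\tilde g$ is mirror symmetric. Then $D(1/2,\cdot)-2=\tilde D(1/(2c),\cdot)-2$ has no simple zero, so $g$ is mirror symmetric too.

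This is the case treated in [BH], and here is a short proof. For $m=0$, write $\varphi=\varphi_+$ and $\psi=\psi_-$. At the $n$-th common eigenvalue, $\varphi=(-1)^n\psi$ and $\tilde\varphi=(-1)^n\tilde\psi$. The argument of Step 5, applied to $(\varphi(r)\tilde\psi(r)-\tilde\varphi(r)\psi(r))/w$, gives $\varphi/\psi=\tilde\varphi/\tilde\psi$. Differentiating in $r$ gives $f\psi^2=\tilde f\tilde\psi^2$. At $\lambda=0$ this is $f=\tilde f$. ∎

It remains to deduce the hypothesis of Proposition 2(2) from the unlabelled spectrum.

## 4. Coincidences between lengths

"Definable" refers to the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [DM]. Parameter integrals of globally subanalytic functions are definable [CLR], so action arcs are definable.

Call an arc *quadratic* if $H^2$ is a quadratic form. This includes straight arcs. A quadratic arc has no singular end, so it belongs to a simple metric. A *match* from $\gamma_1$ to $\gamma_2$ is a map $A\in GL_2(\mathbb R)$ that takes a subarc of $\gamma_1$ into $\gamma_2$. The match is *exact* if $F_2\circ A=F_1$ there.

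**Lemma 3.** *Let $\gamma_1,\gamma_2$ be action arcs of either metric, slightly prolonged past their polar and elliptic ends. If $\gamma_1$ is not quadratic, there are finitely many matches from $\gamma_1$ to $\gamma_2$. If both are quadratic and $q_j$ is nonconstant on $\gamma_1$, finitely many matches preserve $q_j$.*

*Proof.* Both sets of matches are definable. If one is infinite, cell decomposition gives a nonconstant $C^1$ family $A_t$ of matches on a common subarc. Differentiating gives a linear vector field $X=A_t^{-1}\dot A_t\neq0$ tangent to that subarc, and hence to all of $\gamma_1$.

In the second case $XH=Xq_j=0$. This forces $X=0$, because $dH$ and $dq_j$ are generically independent.

In the first case, suppose that $\gamma_1$ has a singular end $p$. If $Xp\ne0$, the orbit of $p$ continues the arc. If $Xp=0$, then $X$ has rank one and the arc is straight. Both are impossible.

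So $\gamma_1$ has a polar end and is the graph $z=J(m)$ of an even function. In the coordinates $(m,z)$, tangency reads $X_{21}m+X_{22}J=(X_{11}m+X_{12}J)J'$. Its even and odd parts are
$$X_{22}J=X_{11}mJ',\qquad X_{21}m=X_{12}JJ'.$$
Since $J(0)>0$ and $J$ is nonconstant, the first equation gives $X_{11}=X_{22}=0$. The second then gives $X=0$ or makes the arc quadratic. ∎

Let $Z$ consist of $0$, the critical values of $f$ and $\tilde f$, and the zeros of $I_e''$ on all non-straight arcs. It is finite by definability. Cut the non-straight arcs of both metrics at $\nu\in Z$, obtaining pieces $\delta_i$ of nonzero curvature.

Let $U_i$ be the open cone of positive multiples of the conormals $(-I',1)$ to $\delta_i$. For $M\in U_i$, let $p_i(M)\in\delta_i$ be the point with conormal $M$, and put
$$\ell_i(M)=\langle M,p_i(M)\rangle .$$
This function is analytic, definable and homogeneous of degree $1$. Its gradient is $p_i(M)$ and its Hessian has rank one. By Lemma 1 the tangent lines stay away from the origin, so $\ell_i(M)\asymp|M|$.

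We use the following counting results. Heights are at most $T$, and $\epsilon>0$ is arbitrary.

* **Pila–Wilkie** [PW, Main Lemma]. In a definable family of subsets of $(0,1)^n$ of dimension less than $n$, the rational points of each member lie on $O(T^\epsilon)$ hypersurfaces of degree $O_\epsilon(1)$. The constants are uniform in the family.
* **Heath-Brown** [HB, Theorems 5 and 6]. An irreducible curve of degree $d$ in $\mathbb P^3$ has $O_{d,\epsilon}(T^{2/d+\epsilon})$ rational points. An absolutely irreducible surface over $\mathbb Q$ of degree $d\ge3$ has $O_{d,\epsilon}(T^{52/27+\epsilon})$ rational points off its lines.

The next lemma is an analogue, for support functions, of Heath-Brown's result on equal values of binary forms [HB, Theorem 8].

**Lemma 4.** *Let $\Gamma$ be an open subarc of a non-quadratic piece $\delta_0$, with conormal cone $U$. Consider the integer solutions of*
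$$\ell_0(M)=\ell_i(M'),\qquad M\in U,\quad M'\in U_i,\quad |M|\le T.$$
*All but $o(T^2)$ of them satisfy $M=A^{\mathsf T}M'$ for a rational match $A$ from $\Gamma$ to $\delta_i$.*

*Proof.* The real solutions form a connected, definable, analytic surface $\Sigma\subset\mathbb P^3(\mathbb R)$. It is parametrised by the product of the curves $\{\ell_0=1\}$ and $\{\ell_i=1\}$, neither of which is straight. In the chart where the four coordinates sum to $1$, it lies in $(0,1)^3$.

Call a real line *special* if it meets $\Sigma$ in an infinite set, and hence in a segment. Consider the projections of the corresponding $2$-plane to $M$ and to $M'$. A projection has rank two exactly when the pulled-back support function is nonlinear. The two pull-backs are equal, and the ranks cannot both be one, since the segment would then be a point. So the plane is a graph $M=A^{\mathsf T}M'$ with $A$ invertible. Differentiating $\ell_0(A^{\mathsf T}M')=\ell_i(M')$ shows that $A$ is a match.

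By Lemma 3 there are finitely many special lines. If one contains two rational points, its $A$ is rational. By o-minimality, other lines meet $\Sigma$ in a uniformly bounded number of points. Discard the rational special lines. By Heath-Brown's bound for curves, any algebraic curve of bounded degree then contains $O(T^{1+\epsilon})$ of the remaining rational points of $\Sigma$.

*Suppose that $\Sigma$ lies in no algebraic surface.* Its rational points lie on $O(T^\epsilon)$ surfaces of bounded degree. By analyticity, each meets $\Sigma$ in dimension at most one, and these intersections form a definable family. Apply Pila–Wilkie to their projections onto the three coordinate planes. The points then lie in $O(T^{4\epsilon})$ algebraic sets of bounded degree on which every pair of coordinates is algebraically dependent. Such sets have dimension at most one. This leaves $O(T^{1+5\epsilon})$ points.

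*Suppose that the Zariski closure $Y$ of $\Sigma$ is a surface.* It is absolutely irreducible and defined over $\mathbb R$. If it is not defined over $\mathbb Q$, expand its equation in a $\mathbb Q$-basis of the coefficients. Its rational points then lie on a fixed curve, and we are done. So assume that it is defined over $\mathbb Q$.

We claim that $\deg Y\ge3$. Otherwise some nonzero quadratic form $Q_1(M)+B(M,M')+Q_2(M')$ vanishes on $\{\ell_0=1\}\times\{\ell_i=1\}$. Differentiating once along each curve gives $B=0$. So $Q_1$ is a nonzero constant on $\{\ell_0=1\}$. Then $\ell_0^2$ is a nondegenerate quadratic form, and by duality so is $H^2$, contrary to hypothesis.

Next, $Y$ contains only finitely many lines. Otherwise its lines cover it. Take a point of $\Sigma$ that is smooth on $Y$ and lies on no special line. Near it $Y(\mathbb R)=\Sigma$, so a line of $Y$ through it is not real. Its conjugate is a second line through the point. Such points are Zariski dense. But a surface with two lines through a general point is a plane or a quadric, by a classical theorem (see [K]).

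Heath-Brown's bound for surfaces now leaves $O(T^{52/27+\epsilon})$ points.

In every case there are $O(T^\sigma)$ primitive exceptions for some $\sigma\in(1,2)$. Summing over multiples preserves this bound. ∎

## 5. Recovering the lattices

Let $p$ lie on a possibly prolonged action arc $\gamma$ of either metric, with symbol $F$. Let $\mathcal A_p$ be the set of pairs $(e,A)$ such that $e$ is an edge of $g$ and $A\in GL_2(\mathbb Q)$ maps a neighbourhood of $p$ in $\gamma$ into the unprolonged arc $\gamma_e$, with $F_e\circ A=F$. Put
$$N_p=\sum_{(e,A)\in\mathcal A_p}\mathbf 1_{A^{-1}\Lambda}.$$
Define $\tilde{\mathcal A}_p$ and $\tilde N_p$ in the same way, using the edges of $\tilde g$.

**Proposition 5.** *If $\gamma$ is not quadratic, then $N_p=\tilde N_p$ for all but finitely many $p\in\gamma$.*

*Proof.* **The trace formula.** A geodesic in a well, with Clairaut constant $\nu$, has length $2\pi\tau_e$ and angular advance $-2\pi I_e'$ per radial oscillation. Hence the closed geodesics belonging to $\delta_i$ have lengths $2\pi\ell_i(M)$, with $M\in U_i\cap\mathbb Z^2$. Every other closed geodesic has $\nu\in Z$ or belongs to a straight arc. The lengths of these lie in finitely many arithmetic progressions, whose members we call *exceptional*. The set of all lengths is locally finite.

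Fix a non-exceptional number $2\pi\ell>0$. Choose a Schwartz function $\phi$ whose Fourier transform equals $1$ near $2\pi\ell$ and has compact support containing neither $0$ nor any other length. The sum $\sum_j\phi(\mu-\sqrt{\lambda_j})$ is the same for both metrics.

Insert a cutoff $\chi(|m|/\sqrt\lambda)$ that is supported away from $Z$ and equals $1$ near the Clairaut constants of the geodesics of length $2\pi\ell$. This changes the sum by $O(\mu^{-\infty})$. Indeed, the cutoff is a pseudodifferential operator, and $\operatorname{tr}(Be^{-it\sqrt\Delta})$ is singular for $t>0$ only at lengths of closed geodesics meeting the microsupport of $B$ [DG].

Apply the Bohr–Sommerfeld rule and Poisson summation on $\Lambda$, and substitute $\xi=(t\nu,tI_e(\nu;1/t))$. The term indexed by $e$ and $M\in\mathbb Z^2$ is
$$2(-1)^{M_2}\iint\phi(\mu-t)\,e^{2\pi it(M_1\nu+M_2I_e(\nu;1/t))}\,t\big(\tau_e+O(t^{-2})\big)\chi(\nu)\,d\nu\,dt .$$
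By non-stationary phase, only the finitely many $(i,M)$ with $\ell_i(M)=\ell$ contribute. Stationary phase gives each of them the expansion
$$2(-1)^{M_2}\mu^{1/2}e^{2\pi i\ell\mu}\,\omega_i(M)\,\Theta_i(M;h),$$
where
$$\omega_i=e^{\frac{i\pi}4\operatorname{sgn}I''}\,\tau\,|M_2I''|^{-1/2},\qquad \Theta_i=e^{2\pi i(\ell_i(M;h)-\ell_i(M))/h}\,B_i(M;h).$$
Here $\ell_i(M;h)=\ell_i(M)+O(h^2)$ is the formal critical value of $M_1\nu+M_2I(\nu;h)$. The series $B_i=1+O(h)$ has coefficients that are finite sums of analytic homogeneous functions of $M$, of nonpositive integer degrees.

Let $\varepsilon_i=1$ for pieces of $g$ and $\varepsilon_i=-1$ for pieces of $\tilde g$. We have shown that, as formal series in $h$,
$$\sum_{\ell_i(M)=\ell}\varepsilon_i(-1)^{M_2}\omega_i(M)\Theta_i(M;h)=0. \tag{7}$$

**Removing accidental coincidences.** There is nothing to prove if $\mathcal A_p$ and $\tilde{\mathcal A}_p$ are empty. Otherwise, after transport by one of the finitely many rational matches, we may assume that $p$ lies in a piece $\delta_0$. Excluding finitely many $p$, choose a small arc $\Gamma\ni p$ such that every rational match from $\Gamma$ to a piece $\delta_i$ maps all of $\Gamma$ into $\delta_i$. Let $\mathcal B$ be the finite set of these pairs $(i,A)$, and let $U$ be the conormal cone of $\Gamma$.

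Choose a lattice $\mathcal M\subset\mathbb Q^2$ containing all the $A^{\mathsf T}\mathbb Z^2$. For a density-one set of $M\in\mathcal M\cap U$, the following hold.

* The number $2\pi\ell_0(M)$ is non-exceptional. Indeed, the exceptions with $|M|\le T$ lie on $O(T)$ strictly convex arcs, each containing $O(T^{2/3})$ lattice points [J].
* Every integer solution of $\ell_i(M')=\ell_0(M)$ is $M'=A^{-\mathsf T}M$ for a unique $(i,A)\in\mathcal B$. Existence is Lemma 4, after clearing denominators. Uniqueness fails only on finitely many lines.

Put $\chi_A(M)=(-1)^{M'_2}$ if $M'=A^{-\mathsf T}M\in\mathbb Z^2$, and $\chi_A(M)=0$ otherwise. In any parametrisation $\delta(s)$ of the piece,
$$|\omega_i|=|\det(\delta,\dot\delta)|\,|\langle M,\ddot\delta\rangle|^{-1/2},$$
and the phase of $\omega_i$ depends only on the sign of $\langle M,\ddot\delta\rangle$. Hence $\omega_i(A^{-\mathsf T}M)=|\det A|\,\omega_0(M)$. On our density-one set, (7) becomes
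$$\sum_{(i,A)\in\mathcal B}c_{i,A}\,\Theta_i(A^{-\mathsf T}M;h)=0,\qquad c_{i,A}=\varepsilon_i|\det A|\,\chi_A(M). \tag{8}$$

Fix a residue class of $\mathcal M$ modulo $\bigcap 2A^{\mathsf T}\mathbb Z^2$. On it the $c_{i,A}$ are constant. Each coefficient of (8) is a finite sum of continuous homogeneous functions. Let $M\to\infty$ towards any direction of $U$ within the density-one set. The component of highest degree must vanish, and inductively all components vanish. So (8), with these constants, holds for every real $M\in U$.

**Separating the symbols.** The series $\ell_i(A^{-\mathsf T}M;h)$ is the support function of the formal level curve of $F_i\circ A$, and its gradient recovers that curve. Grouping the terms of (8) by this series therefore groups them by $F_i\circ A$.

Choose $M$ at which the series of distinct groups differ, and replace $M$ by $sM$. We obtain an identity in $\mathbb C[s,s^{-1}][[h]]$,
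$$\sum_\alpha e^{s\theta_\alpha(h)}b_\alpha=0,$$
with distinct $\theta_\alpha\in h\mathbb C[[h]]$ and with $b_\alpha\in\mathbb C[s^{-1}][[h]]$.

Suppose that exactly $n\ge1$ of the $b_\alpha$ are nonzero. Differentiating in $s$ shows that the $n\times n$ determinant $\det\big((\theta_\alpha+\partial_s)^jb_\alpha\big)_{0\le j<n}$ vanishes. Expand it in powers of $s^{-1}$. Since $\partial_s$ raises the order in $s^{-1}$, the lowest coefficient is the product of the lowest coefficients of the $b_\alpha$ and the Vandermonde determinant of the $\theta_\alpha$. This is nonzero, a contradiction.

So every $b_\alpha$ vanishes. The constant term for the group with symbol $F$ gives, on every residue class,
$$\sum_{\mathcal A_p}|\det A|\,\chi_A=\sum_{\tilde{\mathcal A}_p}|\det A|\,\chi_A .$$
Finally, $\sum_{\xi\in A^{-1}\Lambda}\delta_\xi=|\det A|\sum_M\chi_A(M)e^{2\pi i\langle M,\cdot\rangle}$. Hence $N_p=\tilde N_p$. ∎

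## 6. Quadratic arcs

By Proposition 5, if one metric has a non-quadratic arc, so does the other. In this section both metrics are therefore simple, with quadratic arcs. The Zoll case belongs here.

By Lemma 1, $Q:=H^2=\alpha z^2+\beta m^2$ with $\alpha=(\pi/L)^2$. For any simple metric, Fubini's theorem gives
$$\int_0^{\nu_0}I\,d\nu=\frac{\operatorname{Area}(g)}{8\pi}. \tag{9}$$
Here the left side equals $\frac12\int_0^1(\alpha+\beta s^2)^{-1}ds$, which is strictly monotone in $\beta$. Since $L=\tilde L$, the two metrics have the same $Q$ and the same arc $\gamma$.

Two cases give $F=\tilde F$ at once, and hence isometry by Proposition 2.

* *The ratio $\beta/\alpha$ is irrational.* Then $\ell(M)^2=(M_1-M_2)^2/\beta+M_2^2/\alpha$, and the signs of $M_1-M_2$ and $M_2$ are fixed on the conormal cone. Thus $\ell$ is injective on its rational points. The proof of Proposition 5 applies with $\mathcal B$ consisting of the identity for each metric. The two terms must lie in the same group, so $F=\tilde F$.
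* *All the $q_j$ and $\tilde q_j$ are constant on $\gamma$.* They agree at the polar end by Proposition 2(1), so again $F=\tilde F$.

In the remaining case $\beta/\alpha\in\mathbb Q$, and there is a least $j$ for which $q_j$ or $\tilde q_j$ is nonconstant on $\gamma$.

**Proposition 6.** *In this case both $q_j$ and $\tilde q_j$ are nonconstant, and the conclusion of Proposition 5 holds for both symbols.*

*Proof.* Say that $q_j$ is nonconstant. It suffices to prove $N_p=\tilde N_p$ for the symbol $F$. This produces an exact match, so $\tilde q_j$ is nonconstant and the roles can be exchanged. As before, we may take $p$ on the unprolonged arc.

By Proposition 2(1), $q_i=\tilde q_i=c_iQ^{-i}$ for $i<j$, with constants $c_i$. By Lemma 3, finitely many rational matches carry $q_j$ to $q_j$ or to $\tilde q_j$. Choose a lattice $\mathcal L\subset\mathbb Q^2$ containing $A^{-1}\Lambda$ for all of them. Then $Q(\mathcal L)$ lies in a discrete subgroup of $\mathbb R$.

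Excluding finitely many $p$, choose a small compact arc $\Gamma$ around $p$ and an integer $n\ge j$ with the following property. Each of these matches that applies on a subarc of $\Gamma$ applies on all of $\Gamma$, and it is either exact or has a first discrepancy of index at most $n$ that vanishes nowhere on $\Gamma$.

For $\xi\in\mathcal L$ in the cone over $\Gamma$, with $|\xi|\asymp T$, define the window
$$W_\xi=\Big\{\lambda:\ \Big|\lambda-Q(\xi)-\sum_{i\le n}q_i(\xi)\Big|\le|\xi|^{-2n-3/2}\Big\}.$$
We claim that, for a density-one set of $\xi$, it contains exactly $2N_p(\xi)$ eigenvalues of $g$ and $2\tilde N_p(\xi)$ eigenvalues of $\tilde g$. The functions $N_p$ and $\tilde N_p$ are periodic and supported on $\mathcal L$, so the claim proves the proposition.

The exact matches supply that many eigenvalues, for large $\xi$ off finitely many lines. We must exclude all others.

First consider eigenvalues with $|m|/\sqrt\lambda\notin[\epsilon,\nu_0-\epsilon]$. By Weyl's law, the Bohr–Sommerfeld rule and (9), at most $(c(\epsilon)+o(1))T^2$ of them are relevant, where $c(\epsilon)\to0$ as $\epsilon\to0$. Each lies in $O(1)$ windows. Indeed, it leaves $O(1)$ choices of $Q(\xi)$, and each choice fixes the direction of $\xi$ to within $O(T^{-3/2})$, provided $\Gamma$ avoids the critical points of $q_j$. These eigenvalues therefore affect a set of arbitrarily small upper density.

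Any other eigenvalue in $W_\xi$ has a label $\xi'\in\Lambda$. Write $q^*$ for $q_j$ or $\tilde q_j$, according to the metric, and put $\hat\xi=\xi/H(\xi)$. The difference $d=Q(\xi')-Q(\xi)$ lies in a fixed finite set, and it is zero for large $T$ if $j\ge1$. Moreover
$$q^*(\hat\xi')=q_j(\hat\xi)-d+O(T^{-3/2}).$$
Excluding finitely many more $p$ and shrinking $\Gamma$, we may assume that no set $q_j(\Gamma)-d$ contains a critical or endpoint value of $q^*$. Then
$$\xi'=\Phi(\xi)+O(T^{-1/2}), \tag{10}$$
where $\Phi$ is one of finitely many analytic maps, homogeneous of degree $1$, with $Q\circ\Phi=Q$ and $q^*\circ\Phi=q_j-d$ on $\Gamma$.

If $\Phi$ is a rational linear map $A$, discreteness gives $\xi'=A\xi$ for large $T$, and so $d=0$. Thus $A$ is one of our finitely many matches. By the choice of $n$, it is exact.

Otherwise there are a basis vector $v$ of $\mathcal L$ and a component $\Phi_i$ such that $\partial_v\Phi_i$ is nonconstant or is an irrational constant. It is then irrational in almost every direction. Fix $l_0$. If (10) has a solution in $\Lambda$ both at $\xi$ and at $\xi+lv$, with $1\le l<l_0$, then $l\,\partial_v\Phi_i(\xi)$ is within $o(1)$ of an integer. This happens only on a set of density zero. So the $\xi$ for which (10) is solvable have upper density at most $1/l_0$. Letting $l_0\to\infty$ proves the claim. ∎

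## 7. Proof of the Theorem

By §§5–6 we may assume that exact matches are finite in number, and that $N_p=\tilde N_p$ at all but finitely many points of every prolonged arc.

It is enough to find an exact match between the germs of the two root arcs at their common polar end $(0,L/\pi)$. Such a match fixes that point and preserves the tangent there, which is horizontal in the coordinates $(m,z)$. It is therefore $(m,z)\mapsto(\pm cm,z)$ with $c>0$, and Proposition 2 applies.

### 7.1. One metric is not simple

Suppose that $g$ is not simple. Let $\gamma$ be its root arc, and let $\Gamma$ be the union of $\gamma$, its polar end and $R_0\gamma$. Both ends of $\Gamma$ are singular.

For $p\in\gamma$, the identity shows that $N_p\neq0$. So $\tilde{\mathcal A}_p$ is nonempty for all but finitely many such $p$. By finiteness, some match takes a subarc ending at the singular end of $\gamma$ into an arc of $\tilde g$. That arc must have a singular end, so $\tilde g$ is not simple either.

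Likewise, some exact match $A$ takes a subarc starting at the polar end of $\gamma$ into an arc $\tilde\gamma_e$. Since $\Gamma$ cannot be continued, analyticity gives $A^{-1}\tilde\gamma_e\subset\Gamma$. The arc $\tilde\gamma_e$ has a singular end, which must correspond to an end of $\Gamma$. Both limiting tangents are vertical, so $A$ preserves the axis $m=0$.

Thus $A$ sends the polar end of $\gamma$ to a point of the closure of $\tilde\gamma_e$ on that axis. Only the polar end of the root qualifies. So $A$ is the required match.

### 7.2. Both metrics are simple

Let $p_0=(\nu_0,0)$ be the elliptic end of the arc $\gamma$ of $g$. The linear maps that fix $p_0$ and preserve the germ of $F$ there form a finite group. They also preserve the tangent direction $(-k,1)$. The only possible nontrivial element is therefore
$$R_1(m,y)=(m+2ky,-y).$$
Call $g$ *reflective* if $R_1$ preserves the germ of $F$ and $k\in\mathbb Z$. The latter condition is equivalent to $R_1\Lambda=\Lambda$.

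**Case 1: one metric, say $g$, is not reflective.** Consider the jump of $N_p$ as $p$ crosses $p_0$ along the prolonged arc, into $y>0$. Only matches sending $p_0$ to an end of the target arc contribute. Those sending it to a polar end cancel in pairs $A,R_0A$. So the jump is
$$G=\mathbf 1_\Lambda\qquad\text{or}\qquad G=\mathbf 1_\Lambda-\mathbf 1_{R_1\Lambda},$$
with $k\notin\mathbb Z$ in the second case. In both cases, the lowest points of $\{G>0\}$ in the half-plane $y>0$ form the row $\mathbb Z\times\{\frac12\}$.

The jump of $\tilde N_p$ is also $G$, so it takes positive values. Hence some rational exact match $A$ sends $p_0$ to $\tilde p_0$ and preserves the side $y>0$. Then $G=\tilde G\circ A$, where $\tilde G$ is the analogous jump for $\tilde g$ at its own elliptic end. In particular $\tilde G\ne0$, and $A$ maps the row $\mathbb Z\times\{\frac12\}$ onto itself. It follows that $A(m,y)=(m+ty,y)$ for some $t$.

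The analytic arcs $A\gamma$ and $\tilde\gamma$ start at the same point and agree near it, so one contains the other. By (9) and $\det A=1$, they sweep out sectors of equal area. They therefore coincide. So $A$ takes polar end to polar end, as required.

**Case 2: both metrics are reflective.** The group $\mathcal W=\langle R_0,R_1\rangle$ preserves $\Lambda$, the form
$$Q_k=m^2+2kmy+ky^2=kz^2-(k-1)m^2,$$
and the convex cone $\Omega=\{Q_k>0,\ z>0\}$. On the interval of rays in $\Omega$, it acts as the infinite dihedral group generated by reflections in the rays $m=0$ and $y=0$. The quadrant $m,y\ge0$ is a fundamental domain.

Hence $F$ extends to a $\mathcal W$-invariant symbol on $\Omega$ with analytic coefficients, and $H^2\asymp Q_k$ there. Also, the minimum of $Q_k$ on $\Lambda\cap\Omega$ is $k/4$. It is attained exactly on the orbit of $\xi_0=(0,\frac12)$.

Fix $p\in\gamma$ with $N_p=\tilde N_p$, and let $A$ be a match in $\tilde{\mathcal A}_p$. By analyticity, $\tilde F\circ A=F$ on the convex set $\Omega\cap A^{-1}\tilde\Omega$. Each of $H$ and $\tilde H$ is positive inside its cone and tends to zero at the boundary. Therefore $A\Omega=\tilde\Omega$, and $Q_{\tilde k}\circ A$ is a positive multiple of $Q_k$.

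The same reasoning applies to matches in $\mathcal A_p$. For these the multiple is $1$, because they preserve $H$ and $0<\sup_\Omega Q_k/H^2<\infty$. Consequently $\xi_0$ minimises $Q_k$ on $\Omega\cap\operatorname{supp}N_p$.

Since $N_p=\tilde N_p$, some match $A$ in $\tilde{\mathcal A}_p$ satisfies $A\xi_0\in\Lambda$. We also have $A^{-1}\Lambda\subset\operatorname{supp}N_p$. So $A\xi_0$ minimises $Q_{\tilde k}$ on $\Lambda\cap\tilde\Omega$, and hence lies in $\tilde{\mathcal W}\xi_0$. After composition with an element of $\tilde{\mathcal W}$, the map $A$ fixes $\xi_0$ and still satisfies $\tilde F\circ A=F$. It is an exact match at the polar end. This proves the Theorem. ∎

## References

[AM] A. Abbondandolo, M. Mazzucchelli, *Length spectrum rigidity and flexibility of spheres of revolution with one equator*, SIGMA (2026), paper 116; arXiv:2601.16804.

[BH] J. Brüning, E. Heintze, *Spektrale Starrheit gewisser Drehflächen*, Math. Ann. 269 (1984).

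[C1] Y. Colin de Verdière, *Bohr–Sommerfeld rules to all orders*, Ann. Henri Poincaré 6 (2005).

[C2] Y. Colin de Verdière, *A semi-classical inverse problem II: reconstruction of the potential*, Progr. Math. 292 (2011).

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. 44 (2000).

[DG] J. J. Duistermaat, V. Guillemin, *The spectrum of positive elliptic operators and periodic bicharacteristics*, Invent. Math. 29 (1975).

[DM] L. van den Dries, C. Miller, *On the real exponential field with restricted analytic functions*, Israel J. Math. 85 (1994).

[DMS] E. Dryden, D. Macedo, R. Sena-Dias, *Recovering $S^1$-invariant metrics on $S^2$ from the equivariant spectrum*, arXiv:1501.02830.

[Du] J. L. Dunham, *The Wentzel–Brillouin–Kramers method of solving the wave equation*, Phys. Rev. 41 (1932).

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

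[J] V. Jarník, *Über die Gitterpunkte auf konvexen Kurven*, Math. Z. 24 (1926).

[K] J. Kollár, *Szemerédi–Trotter-type theorems in dimension 3*, Adv. Math. 271 (2015).

[Le] N. Levinson, *The inverse Sturm–Liouville problem*, Mat. Tidsskr. B (1949).

[Ma] V. A. Marchenko, *Sturm–Liouville Operators and Applications*, Birkhäuser, 1986.

[PW] J. Pila, A. J. Wilkie, *The rational points of a definable set*, Duke Math. J. 133 (2006).

[V] S. Vũ Ngọc, *Symplectic inverse spectral theory for pseudodifferential operators*, arXiv preprint (2008); Progr. Math. 292 (2011).

[Z] S. Zelditch, *The inverse spectral problem for surfaces of revolution*, J. Differential Geom. 49 (1998); arXiv:math-ph/0002012.
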